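\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vs}{\varsigma}

\begin{document}
\centerline{\large\bf Analytic proof of the existence of a robustly transitive}
\centerline{\large\bf wild attractor in a four-dimensional system}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove, without computer assistance, that an explicit cubic system of four differential equations has a $C^1$-robustly transitive attractor which contains a saddle-focus and a wild hyperbolic set. Robustly transitive wild attractors of flows with equilibria were known from dimension five on, and are impossible in dimension three. The proof rests on a new criterion for the birth of such an attractor from a homoclinic butterfly, which we verify by computing a complex separatrix value in an integrable limit. As an application, we show that these attractors are born at a local bifurcation of codimension three in systems with a symmetry.
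\end{abstract}

\section{Introduction}

Our aim is to establish the birth of a wild spiral attractor in the system
\begin{equation}\label{sys}
\begin{array}{l}
\dot X=Y,\\
\dot Y=X-\lambda Y+\nu X^2Y-X^3-XZ,\\
\dot Z=-\alpha Z+\omega W+\beta X^2,\\
\dot W=-\alpha W-\omega Z.
\end{array}
\end{equation}
At $\nu=\omega=0$ the first three equations form the extended Lorenz model, for which Ovsyannikov and Turaev \cite{OT} proved the existence of the Lorenz attractor. We have added a van der Pol term and a rotation, which turns the origin into a saddle-focus.

A compact invariant set $\Lambda$ of a four-dimensional flow will be called a {\em transitive wild spiral attractor} if it has the following properties.
\begin{itemize}
\item[(A1)] $\Lambda$ is the maximal invariant set in an absorbing neighbourhood.
\item[(A2)] $\Lambda$ has a dense orbit and contains a saddle-focus with one-dimensional unstable manifold.
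\item[(A3)] $\Lambda$ is pseudohyperbolic: it has a dominated splitting $E^{ss}\oplus E^{cu}$, where the line $E^{ss}$ is uniformly contracted and three-dimensional volumes in $E^{cu}$ are uniformly expanded.
\item[(A4)] $\Lambda$ contains a basic hyperbolic set and an orbit of tangency between the stable and unstable manifolds of this set.
\end{itemize}

Turaev and Shilnikov \cite{TS} built a geometric model of a wild spiral attractor in $\mathbb R^4$. Their attractor is chain-transitive. As pointed out in \cite{BKR}, it is not known whether it is isolated or transitive. Bam\'on, Kiwi and Rivera-Letelier \cite{BKR} obtained robustly transitive wild attractors in dimensions $n\ge5$. Recently Arbieto, Britto, Morales and Rego \cite{ABMR} constructed robustly transitive singular attractors which are not sectional-hyperbolic, again for $n\geq5$. The four-dimensional example of \cite{LYYZ} is a Lyapunov stable chain class away from tangencies. In dimension three, every $C^1$-robustly transitive attractor with an equilibrium is singular-hyperbolic \cite{MPP}, which excludes both saddle-foci and tangencies. So dimension four was the remaining case.

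A second problem is to find a wild spiral attractor in concrete equations. Gonchenko, Kazakov and Turaev \cite{GKT} found one numerically in a four-dimensional Lorenz system proposed in \cite{book}. We know of no proof for any explicit system. The next theorem solves both problems.

\begin{thm}\label{main}
Let $\omega$ be large enough. For all sufficiently small $\lambda>0$, with at most countably many exceptions, there are functions $\alpha(\beta)$ and $\nu(\beta)$ such that for every small $\beta>0$ system (\ref{sys}), and every system $C^1$-close to it, has a transitive wild spiral attractor. As $\beta\to0$, we have $\alpha\asymp1/\ln(1/\beta)$ and $\nu\to\frac54\lambda+O(\lambda^2)$.
\end{thm}

In particular, the attractor exists for an open set of parameter values. By (A4) it is not sectional-hyperbolic. Since it lies in a bounded region of $\mathbb R^4$, every four-manifold carries a $C^1$-open set of flows with such an attractor.

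The plan comes from \cite{OT}. One finds a degenerate homoclinic butterfly near an integrable limit, computes a separatrix value there, and applies a criterion that turns this finite information into a robust attractor. No such criterion was available for wild attractors, and we prove one in \S~\ref{crit}. Theorem~\ref{main} is derived from it in \S~\ref{model}. In \S~\ref{local} we apply the criterion to a local bifurcation.

\section{A criterion of the birth of a wild spiral attractor}\label{crit}

The situation we have in mind is an attracting planar figure-eight, weakly coupled to a fast and weakly damped oscillator. Fix $\kappa>0$ and $q>1$. Consider a family of $C^1$ vector fields $F_\beta$ in $\mathbb R^4$, $\beta\to+0$, and put $L=\ln(1/\beta)$. No symmetry is assumed.\medskip

\noindent{\bf Saddle-focus.} There are coordinates $(x,y,\xi)\in\mathbb R\times\mathbb R\times\mathbb C$ such that in the box $B=\{|x|\le1,\ |y|\le1,\ |\xi|\le3\}$ the field is within $C^1$-distance $\delta=o(\beta^q)$ of
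$$\dot x=x,\qquad \dot y=-\sigma y,\qquad \dot\xi=-s\xi,\qquad s=\alpha+i\omega .$$
The numbers $\sigma,\omega,\alpha L$ have finite limits as $\beta\to0$, with $\lim\sigma>q$ and $\lim\alpha L>0$.\medskip

\noindent{\bf Homoclinic butterfly.} For some complex $\rho$ with $|\rho|\beta^{-\alpha}\to1$, consider the two cylinders
$$\Pi_\vs=\{x=\vs,\ \xi=\rho w,\ y=\beta^q\eta:\ |w|\le2,\ |\eta|\le1\},\qquad \vs=\pm1,$$
and write $w=a+ib$. The orbits from $\Pi_\vs$ leave $B$ and first return to it through the face $y=\vs$. The flight time is bounded in $C^1$, as a function of $(w,\eta)$, uniformly in $\beta$. The arrival point is given by
\begin{equation}\label{glob}
\vs x=\beta u,\qquad u=\tfrac35+b+\chi_1(w,\eta),\qquad \xi=1+\kappa w+\chi_2(w,\eta),
\end{equation}
where $\|\chi_{1,2}\|_{C^1}<\varepsilon$.

\begin{thm}\label{criterion}
For every sufficiently small $\kappa$ there is $\omega_0$ with the following property. Given $\omega_1\geq\omega_0$, there is $\varepsilon>0$ such that, if the two conditions hold and $\omega_0\le|\omega|\le\omega_1$, then for all small $\beta$ the field $F_\beta$ and all $C^1$-close fields have a transitive wild spiral attractor.
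\end{thm}

{\bf Proof.} We use only the bounds listed in the two conditions. At fixed $\beta$ they survive $C^1$-small perturbations, so it is enough to treat $F_\beta$.

The constants are chosen in the order $\kappa,\omega_0,\varepsilon,\beta$, with $\omega_0\gg\kappa^{-2}$. We write $o(1)$ for a quantity that becomes arbitrarily small, at fixed $\kappa$ and $\omega_1$, when $\varepsilon$ and then $\beta$ are small. Constants $c>0$ and those in $O(\cdot)$ are absolute, except that a constant multiplying $\delta$ may depend on $\omega_1$ and $\sigma$. Note that $\delta\ll\beta$ and $\delta\ll\alpha\ll1$.\medskip

\noindent{\bf Step 1. The Poincar\'e map.} The box contains a saddle-focus $O$. Its unstable separatrices meet $\Pi=\Pi_+\cup\Pi_-$ at points $M_\pm$ with $w,\eta=o(1)$. The points of $\Pi$ whose orbits arrive on $W^s_{loc}(O)$ form a surface $\Pi_0$, which in each cylinder is $C^1$-close to the plane $b=-3/5$. Any other orbit crosses $B$ in a finite time, denoted by $L+\tau$, and leaves it through $|x|=1$. This defines the map $T:(w,\eta)\mapsto(\bar w,\bar\eta)$. We set $\tau=\infty$ on $\Pi_0$. From each side of $\Pi_0$, the map extends continuously to $\Pi_0$ by one of the values $M_\pm$.

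The difference of two solutions in $B$ satisfies a linear system whose matrix is $\delta$-close to ${\rm diag}(1,-\sigma,-s)$. So does a solution of the variational equation. The rates $1,-\alpha,-\sigma$ are separated. Hence a substitution $z=S(t)\tilde z$ splits this system into three blocks with coefficients $O(\delta)$-close to $1$, $-\sigma$ and $-s$, where $S=I+O(\delta)$ uniformly in the length of the time interval \cite{Cop}. We call this {\em decoupling}.

Suppose that $z_x(t_1)=0$ at the end of an interval $[0,t_1]$. Then $\tilde z_x(t_1)$ is an $O(\delta)$-small linear function of the other components, and $\tilde z_x$ decays in backward time. Therefore
\begin{equation}\label{lin}
\begin{array}{l}
z_x(0)=O(\delta)|z(0)|,\qquad z_\xi(t_1)=e^{-st_1}K\bigl(z_\xi(0)+O(\delta)|z(0)|\bigr),\\[3pt]
|z_y(t_1)|\le O(\delta)|z_\xi(t_1)|+O\bigl(e^{-(\sigma-O(\delta))t_1}\bigr)|z(0)|,
\end{array}
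\end{equation}
where $K$ is a real-linear operator with $\|K^{\pm1}-I\|\le e^{O(\delta)(t_1+1)}-1$.

Below, $\|\Delta\|=|\Delta w|+|\Delta\eta|$ and $\|d\|=|dw|+|d\eta|$. The letter $\xi$ refers to the arrival point (\ref{glob}), and $\theta=\arg(\beta^s/\rho)$. Upper signs correspond to orbits that return to the same cylinder.

\begin{lem}\label{est}
We have $\tau>-1$ and
\begin{equation}\label{c0}
u=\pm e^{-\tau}+o(1),\qquad \bar w=e^{i\theta-s\tau}(1+\kappa w)+o(1),\qquad\bar\eta=o(1),
\end{equation}
\begin{equation}\label{c1}
\begin{array}{l}
du=\mp ke^{-\tau}d\tau+o(1)\|d\|,\\[3pt]
d\bar w=e^{i\theta-s\tau}K\bigl(d\xi-s\xi\,d\tau+o(1)(|d\tau|+\|d\|)\bigr).
\end{array}
\end{equation}
Here $k^{\pm1},\|K^{\pm1}\|\le2e^{\tau/20}$, while $k=1+o(1)$ and $K=I+o(1)$ for bounded $\tau$. For two points of one cylinder on the same side of $\Pi_0$ with $|\Delta\tau|\le1/|\omega|$, and likewise for tangent vectors,
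\begin{equation}\label{two}
\begin{array}{l}
|\Delta\bar w|\ge ce^{-\tau/10}\bigl(|\omega\Delta\tau|+\kappa|\Delta w|-o(1)|\Delta\eta|\bigr),\\[3pt]
|\Delta\bar\eta|\le o(1)\bigl(|\Delta\bar w|+e^{-\tau}(|\Delta\tau|+\|\Delta\|)\bigr).
\end{array}
\end{equation}
\end{lem}

{\bf Proof.} By variation of constants, the entry value of $|x|$ is $e^{-L-\tau}+O(\delta)$. The exit values of $\xi$ and $y$ are $e^{-s(L+\tau)}\xi+O(\delta/\alpha)$ and $O(e^{-\sigma(L+\tau)}+\delta)$. This gives (\ref{c0}), and $\tau>-1$ because $|u|<2.7$.

Let $v$ be a variation of the entry point. The solution of the variational equation with $z(0)=v+F_\beta\,d\tau$ ends at the variation of the exit point, so $z_x(L+\tau)=0$. Now (\ref{lin}) gives the second line of (\ref{c1}); the factor $\beta^\alpha/|\rho|$ is absorbed in $K$.

The component $\tilde z_x$ of every solution is multiplied during the passage by the same number $m=e^{(1+O(\delta))(L+\tau)}$. At the exit, it equals $\pm\vs+O(\delta)$ for the solution $F_\beta$, and $O(\delta)|z(0)|$ for $z$. At the entry, $\tilde v_x=dx+O(\delta)|v|$. Hence
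$$\vs\,dx=\mp m^{-1}(1+O(\delta))\,d\tau+O(\delta)|v|.$$
Division by $\beta$ gives the first line of (\ref{c1}). The bounds on $k$ and $K$ follow from $\delta L\to0$.

To prove (\ref{two}), order the points so that $\Delta\tau\ge0$. Advance the second entry point by the time $\Delta\tau$. The two orbits then exit simultaneously, so (\ref{lin}) applies to their difference, for which
$$z_x(0)=e^{\Delta\tau}x_2-x_1+O(\delta\Delta\tau),\qquad z_\xi(0)=e^{-s\Delta\tau}\xi_2-\xi_1+O(\delta\Delta\tau).$$
The first formula in (\ref{lin}) yields $|\Delta b|\le3|\Delta\tau|+o(1)\|\Delta\|$. Next, $e^{-s\Delta\tau}\xi_2-\xi_1=\xi_1(e^\Omega-1)$, where $|\Omega|\le2$ and
$$\Omega=\kappa\Delta a-i\omega\Delta\tau+i\kappa\Delta b-\alpha\Delta\tau+O(\kappa^2)|\Delta w|+o(1)\|\Delta\|.$$
The first two terms are orthogonal, and $\Delta b$ has just been bounded. Thus
$$|e^\Omega-1|\ge c(|\omega\Delta\tau|+\kappa|\Delta w|)-o(1)|\Delta\eta|.$$
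The other two formulas in (\ref{lin}) now give (\ref{two}), since $\sigma>q$ and $\delta=o(\beta^q)$. $\Box$\medskip

A {\em vertical curve} is a $C^1$ graph $w=\psi(\eta)$, $|\eta|\le1$, with $|\psi'|\le\kappa^2$. A {\em sheet} is a measurable subset $G$ of a $C^1$ surface in one cylinder, such that $|d\eta|\le|dw|$ on the tangent planes and $|\Delta\eta|\le|\Delta w|$ for any two points of $G$. A sheet projects injectively to the $w$-plane. The area of the projection is denoted by $|G|$, so $|G|\le4\pi$. A {\em strip} is a set on one side of $\Pi_0$ in one cylinder, defined by restricting $\tau$ to an interval of length $1/|\omega|$.

\begin{lem}\label{geo}
{\rm(a)} The map $T$ takes the part of a sheet lying in a strip to a sheet. On every plane with $|d\eta|\le|dw|$, the Jacobian of $dw\mapsto d\bar w$ is at least $c\kappa|\omega|e^{\tau/2}$.

{\rm(b)} Let $T(p)$ lie on a vertical curve $\bar\ell$, and let $|w(p)|\le3/2$. Then $p$ lies on a vertical curve $\ell$ of slope $o(1)$ such that $T(\ell)\subset\bar\ell$, and $|d\bar\eta|\le|d\eta|/2$ along $\ell$.
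\end{lem}

{\bf Proof.} (a) If $|\Delta\eta|\le|\Delta w|$, then (\ref{two}) gives $|\Delta\bar\eta|\le o(1)|\Delta\bar w|$. The same holds for tangent vectors, which proves the first claim.

On the given plane, $d\tau=\mp k^{-1}e^\tau(db+o(1)|dw|)$. Take a unit vector $e_1=1+o(1)$ in the kernel of $d\tau$, and put $e_2=ie_1$. The bracket in the second line of (\ref{c1}) equals $\kappa+o(1)$ on $e_1$ and $-i\omega\,d\tau(e_2)(1+O(\kappa))$ on $e_2$. So the Jacobian is at least
$$c\kappa|\omega|k^{-1}e^{\tau}\cdot e^{-2\alpha\tau}\|K^{-1}\|^{-2}\ge c\kappa|\omega|e^{\tau/2}.$$

(b) If $|d\bar w|\le|d\bar\eta|$, the two inequalities (\ref{two}) imply $|dw|+|d\tau|+|d\bar\eta|\le o(1)|d\eta|$. Thus the preimage of $\bar\ell$ near $p$ is a graph over $\eta$, along which $w$, $\tau$ and $\bar\eta$ vary by $o(1)$. It cannot reach $\Pi_0$ or $|w|=2$, so it continues up to $\eta=\pm1$. $\Box$\medskip

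\noindent{\bf Step 2. The absorbing domain.} By (\ref{c0}), $T$ maps $\Pi\setminus\Pi_0$ into the interior of $\Pi$. Every orbit from a small ball around $O$ either tends to $O$ or reaches the interior of $\Pi$. Let $\cal D$ be the closure of the union of the forward orbits of this ball and of $\Pi$. Let $\Lambda$ be the maximal invariant set in $\cal D$.

An orbit in $\Lambda$ either stays in $B$ for all large negative times, and then it is $O$ or a separatrix, or it crosses $\Pi$ infinitely often in the past. In both cases it lies in the interior of $\cal D$. This proves (A1). By compactness, the domains $\cal D$ of all close systems contain a common neighbourhood of $\Lambda$, so one absorbing neighbourhood serves all of them.

It is convenient to measure the radius by $r(w)=(|w|-1)/\kappa$. Applying (\ref{c0}) twice, we see that $r\le1.1$ on $\Lambda\cap\Pi$.\medskip

\noindent{\bf Step 3. Pseudohyperbolicity.} Let $\Lambda_0$ be the set of points of $\Lambda$ whose backward orbit stays in $B$ for at least the time $L-1$. It contains $O$ and $\Lambda\cap\Pi$. For a large constant $H$, consider the cone
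$$C_H=\{|z_x|+|z_\xi|\le H\beta^{-q}|z_y|\}.$$
Follow a point of $\Lambda_0$ backward for unit time. If it is still in $\Lambda_0$, decoupling shows that $C_H$ has been mapped into $C_{H/2}$.

Otherwise, follow it back to $\Pi$, which takes a bounded time. At the entry face, decoupling shows that a vector from $C_H$ has become proportional to $z=(o(\beta),1,o(1))$. Write $z=\varrho F_\beta+v'$ with $v'$ tangent to the face. Then $\varrho=-\vs/\sigma+o(1)$, and $v'$ has the components
$$du=-\varrho u+o(1),\qquad d\xi=\varrho s\xi+o(1).$$
Hence $|\im d\xi-\kappa\,du|\ge|\varrho\omega|/2$.

Let $v=(dw,d\eta)$ be the preimage of $v'$ under the map (\ref{glob}). By (\ref{glob}),
$$\im d\xi-\kappa\,du=O(\varepsilon)\|v\|,\qquad \kappa\,dw=d\xi+O(\varepsilon)\|v\|.$$
It follows that $|\varrho|+|dw|\le o(1)|d\eta|$. The preimage of $z$ under the flow is $v$ plus a multiple of $F_\beta$, with a coefficient at most ${\rm const}\cdot|d\eta|$. The $y$-component of $F_\beta$ on $\Lambda\cap\Pi$ is $o(\beta^q)$. So this preimage has $z_y=\beta^qd\eta\,(1+o(1))$ and $|z_x|+|z_\xi|\le H_0|d\eta|$, where $H_0\geq1$ does not depend on $H$ or $\beta$. With $H=4H_0$, it lies in $C_{H/2}$.

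Every backward orbit in $\Lambda$ reaches $\Lambda_0$ in a bounded time. By the cone criterion \cite{BG}, $\Lambda$ has a dominated splitting $E^{ss}\oplus E^{cu}$ with $\dim E^{ss}=1$. On $\Lambda\cap\Pi$ we have $E^{ss}\subset C_H$ and $E^{cu}\cap C_H=\{0\}$.

Uniform contraction and uniform volume expansion can be checked on ergodic measures. At $O$, the two exponents are close to $-\sigma$ and $1-2\alpha$. For any other ergodic measure, typical orbits cross $\Pi$ with positive frequency. We have seen that $E^{ss}$ is vertical modulo $F_\beta$. So its $\eta$-component is at least halved at each return, by Lemma~\ref{geo}(b). Thus $E^{ss}$ is contracted, and hence $F_\beta\in E^{cu}$. The plane $E^{cu}\cap T\Pi$ misses $C_H$, so it satisfies $|d\eta|\le|dw|$. By Lemma~\ref{geo}(a), its area is at least doubled at each return. This proves (A3).\medskip

\noindent{\bf Step 4. Two horseshoes.} In the region $|u|\ge1/20$, Lemma~\ref{est} shows that $T$ is $o(1)$-close in $C^1$ to the map
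\begin{equation}\label{lim}
\bar w=e^{i\theta}\,\bigl|\tfrac35+b\bigr|^{i\omega}(1+\kappa w),\qquad\bar\eta=0.
\end{equation}
In this region $r(\bar w)=a+O(\kappa)$. The argument of $\bar w$ has derivative of order $|\omega|$ in $b$, and $O(\kappa)$ in $a$.

Let $D_\vs=\{|a-1|\le1/4,\ |b|\le1/2\}\subset\Pi_\vs$. Here $u>0$, so $T(D_\vs)\subset\Pi_\vs$. The set $D_\vs\cap T^{-1}D_\vs$ consists of slabs, whose thickness and spacing in $b$ are $O(1/|\omega|)$. We discard the slabs cut by the faces $b=\pm1/2$. All slabs that meet $\{|b|\le0.45\}$ are kept.

On a slab we can solve for $(\bar a,\bar\eta,b)$ in terms of $(a,\eta,\bar b)$. We have $\bar a=(|\bar w|^2-\bar b^2)^{1/2}\in[0.85,1.05]$, and
$$|\Delta b|\le O(1/|\omega|)(|\Delta a|+|\Delta\bar b|)+o(1)|\Delta\eta|,$$
$$|\Delta\bar a|\le O(\kappa)|\Delta a|+0.7|\Delta\bar b|+o(1)|\Delta\eta|,$$
while the derivatives of $\bar\eta$ are $o(1)$. So this cross-map is a contraction in the norm $\max(|a|,|\eta|,10|b|)$.

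Consequently, the orbits that stay in the slabs form a hyperbolic set $\Gamma_\vs$ conjugate to a full shift, with unstable cone $\max(|da|,|d\eta|)\le10|db|$. Its local stable manifolds are graphs $b=b(a,\eta)$ across $D_\vs$. Its local unstable manifolds are graphs over $|b|\le1/2$. A point whose whole backward orbit lies in the slabs belongs to $W^u(\Gamma_\vs)$. Clearly $W^u(\Gamma_\vs)\subset\Lambda$.

Each slab contains a fixed point. Choose one, $P_\vs$, with $-0.44<b<-0.3$. Then $W^u(P_\vs)$ is dense in $W^u(\Gamma_\vs)$. Also, $P_\vs$ lies in the interior of the annular region
$${\cal A}=\{1/2\le|w|\le1+0.97\kappa\}.$$

\noindent{\bf Step 5. Density of the unstable manifolds.}

\begin{lem}\label{cover}
Every vertical curve in $\Pi_\vs$ that meets $\cal A$ contains a point of $W^u(\Gamma_\vs)$.
\end{lem}

{\bf Proof.} Let the curve $\bar\ell$ be $w=\psi(\eta)$. We first find a preimage of one of its points in the slice $\eta=0$ of $\Pi_\vs$.

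Move clockwise along the circle $r=0.93$, from the positive real axis down to $\Pi_0$. By (\ref{c1}), $\tau$ increases monotonically to infinity, and $(\tau,r)$ are coordinates near this arc. The quantity $e^{-\alpha\tau}|1+\kappa w|$ starts above $1+0.98\kappa$ and tends to zero. So it equals $|\psi(0)|$ at some point. Shift $\tau$ by $O(1/|\omega|)$ to a value $\tau_1$ at which $e^{i\theta-s\tau}(1+\kappa w)$ has the same argument as $\psi(0)$. This changes its log-modulus by $O(\kappa/|\omega|)+o(1)$.

Consider the function $\ln(\bar w/\psi(\bar\eta))$ on the rectangle $|\tau-\tau_1|\le1/|\omega|$, $|r-0.93|\le0.01$. By (\ref{c0}), its imaginary part has opposite signs on the sides $\tau=\tau_1\pm1/|\omega|$. Its real part has opposite signs on the other two sides, because a change of $r$ by $0.01$ changes $\ln|1+\kappa w|$ by at least $c\kappa^2$. By the Poincar\'e--Miranda theorem the function has a zero.

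Lemma~\ref{geo}(b) now gives a vertical curve $\ell_1\subset\Pi_\vs$ with $T(\ell_1)\subset\bar\ell$, on which $|r-0.93|\le0.02$. Repeating the construction, we get curves $\ell_n$ with the same bound on $r$ and with $T(\ell_{n+1})\subset\ell_n$.

For $n\ge2$, the bound $r\ge0.91$ on $\ell_{n-1}$ and (\ref{c0}) force $a\ge0.9$ on $\ell_n$. Hence $\ell_n\subset D_\vs\cap\{|b|\le0.45\}$. A point in the intersection of the nested arcs $T^n(\ell_n)$ therefore lies in $W^u(\Gamma_\vs)$. $\Box$

\begin{lem}\label{unst}
The set $W^u(P_+)\cup W^u(P_-)$ is dense in $\Lambda\cap\Pi$.
\end{lem}

{\bf Proof.} The image of $W^u_{loc}(P_+)$ winds around the origin near $|w|=1$, so it crosses $\Pi_0$. Hence $W^u(P_+)$ accumulates on $M_\pm$ and on their iterates. Any other point $p\in\Lambda\cap\Pi$ has an infinite backward orbit $p_n=T^{-n}p$.

Suppose that $p_n\in\cal A$ for infinitely many $n$. Pull back the segment $w=w(p)$ along this orbit by Lemma~\ref{geo}(b). We get vertical curves $\ell_n\ni p_n$ such that $T^n(\ell_n)$ has length $O(2^{-n})$. By Lemma~\ref{cover}, $p$ is in the closure of $W^u(\Gamma_+)\cup W^u(\Gamma_-)$.

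Suppose now that $p_n\notin\cal A$ for all large $n$. If $|w(p_n)|<1/2$, then (\ref{c0}) gives $u(p_{n+1})=o(1)$, so $|w(p_{n+1})|>1/2$. Thus $r(p_n)>0.97$ for some large $n$. By (\ref{c0}), $a(p_{n+1})\ge0.96$. Since $p_{n+1}\notin\cal A$, we have $r(p_{n+1})>0.97$, and so on by induction. As $r\le1.1$, all these points have $|b|\le0.3$ and $u>0$. So they lie in the slabs of one cylinder, and $p\in W^u(\Gamma_\vs)$. $\Box$\medskip

\noindent{\bf Step 6. Density of the stable manifolds.}

\begin{lem}\label{st}
Each of $W^s(P_+)$ and $W^s(P_-)$ is dense in $\Pi$.
\end{lem}

{\bf Proof.} By Lemma~\ref{geo}(a), the Jacobian on the strip $j/|\omega|\le\tau-\tau_0\le(j+1)/|\omega|$ is at least $J_j=c\kappa|\omega|e^{(\tau_0+j/|\omega|)/2}$. Fix $\tau_0\ge3$, depending only on $\kappa$, such that $\sum_{j\ge0}J_j^{-1}<1/4$. Call a path in $\Pi$ {\em long} if $\tau\le\tau_0+1$ on it and the values of $\tau$ cover an interval of length $20/|\omega|$.

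By (\ref{c0}), the image of a long path makes more than two turns in the annulus $|r|\le3$ of some cylinder $\Pi_\vs$. It passes through $D_\vs$ from one face $b=\pm1/2$ to the other. So it meets infinitely many disjoint local stable manifolds contained in $W^s(P_\vs)$. It also crosses the layer $-0.9\le b\le-0.7$, so it contains a long path that is mapped to $\Pi_{-\vs}$. Thus every long path has infinitely many points in each of $W^s(P_\pm)$.

Let $V\subset\Pi$ be open. We construct path-connected sets $V_n$, each contained in $T^n(V)$ apart from finitely many points, and sheets $G_n\subset V_n$. Start with a disc $V_0=G_0\subset V$ in a plane $\eta={\rm const}$. If $V_n$ contains a long path, the lemma follows. Otherwise there are two cases.

{\em Some point of $V_n$ has $\tau<\tau_0$.} Then $\tau$ differs from its value at this point by less than $20/|\omega|$ throughout $V_n$. So $V_n$ is covered by $40$ strips. As $\kappa|\omega|$ is large, the part of $G_n$ in one of them is mapped to a sheet $G_{n+1}$ with $|G_{n+1}|\ge2|G_n|$. Put $V_{n+1}=T(V_n)$.

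{\em We have $\tau\ge\tau_0$ on all of $V_n$.} The surface $\Pi_0$ is transverse to the sheet, so it meets $G_n$ in a set of zero area. The rest of $G_n$ is covered by the strips with $j\geq0$ on the two sides of $\Pi_0$. Since $2\sum J_j^{-1}<1/2$, the part of $G_n$ in one of these strips is mapped to a sheet $G_{n+1}$ with $|G_{n+1}|\ge2|G_n|$.

In this second case, take the part of $V_n$ on the corresponding closed side of $\Pi_0$. Let $V_{n+1}$ be its image under the continuous extension of $T$. If $V_n$ meets $\Pi_0$, every point of this part is joined to $\Pi_0$ by a path within it, and $\Pi_0$ is sent to a single point $M_\pm$. So $V_{n+1}$ is path-connected, and at most one exceptional point has been added.

The area of a sheet is at most $4\pi$, so the construction must stop at a long path. $\Box$\medskip

\noindent{\bf Step 7. Transitivity.} Let $U_1,U_2\subset\Pi$ be open sets that meet $\Lambda$. We need an orbit {\em of $\Lambda$} that goes from $U_1$ to $U_2$. By Lemma~\ref{unst}, there are points $p_i\in U_i\cap W^u(P_{\vs_i})$. Take $n$ so large that $T^{-n}p_1$ is interior to $\cal A$ and the balls of radius $2^{3-n}$ around $p_i$ lie in $U_i$.

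By Lemma~\ref{st} and the $\lambda$-lemma, there is a point $p\in\cal A$ near $T^{-n}p_1$ such that $T^np$ is $2^{-n}$-close to $p_1$ and $T^{n'}p$ is $2^{-n}$-close to $p_2$, for some $n'>n$. Pull back the vertical segment through $T^{n'}p$ to a vertical curve $\ell\ni p$. By Lemma~\ref{geo}(b), $T^n(\ell)\subset U_1$ and $T^{n'}(\ell)\subset U_2$. By Lemma~\ref{cover}, $\ell$ contains a point of $\Lambda$.

The orbits that cross $\Pi$ fill $\Lambda\setminus\{O\}$, which is dense in $\Lambda$. So the flow on $\Lambda$ is topologically transitive, and (A2) follows.\medskip

\noindent{\bf Step 8. The tangency.} We work in $\Pi_+$. A {\em fold} is a $C^1$ surface $w=\psi(\upsilon,\eta)$, $\upsilon\in[0,1]$, $|\eta|\le1$, with the following properties:
\begin{itemize}
\item $\partial_\upsilon\psi\ne0$, $|\partial_\eta\psi|\le\kappa^2$, and the range of $\psi$ has diameter at most $1/2$;
\item on the curve $\eta=0$ we have $r\le0.97$, with equality at both ends, and $\min r\in[0.92,0.94]$.
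\end{itemize}

By (\ref{lim}), the preimage of $W^s_{loc}(P_+)$ in the region $|a|\le1/4$, $|b-1|\le1/10$ contains graphs $b=b(a,\eta)$. Their slope is $O(1/|\omega|)$, and their heights are spaced by $O(1/|\omega|)$. Take the one at the height $1+0.93\kappa+O(1/|\omega|)$ and cut it where $r=0.97$ on $\eta=0$. This gives a fold $\Sigma_0\subset W^s(P_+)$.

We claim that the preimage of any fold contains a fold lying in $D_+\cap\{|b|\le0.45\}$. By (\ref{lim}) and the implicit function theorem, the branches of the argument give preimages $w=\psi_j(\upsilon,\eta)$ with
$$\re\psi_j=r(\psi)+O(\kappa),\qquad\im\psi_j=b_j+O(1/|\omega|).$$
Here $\partial_\upsilon\psi_j\ne0$, $\partial_\eta\psi_j=o(1)$, and the numbers $b_j$ are spaced by $O(1/|\omega|)$ in $[-0.45,-0.2]$.

As $b_j$ runs through this interval, $\min_\upsilon|\psi_j(\upsilon,0)|$ passes from above $1.01$ to below $0.98$, in steps $O(1/|\omega|)\ll\kappa$. So $\min r\in[0.92,0.94]$ for some $j$. At the two ends, $a$ exceeds its minimum by at least $0.02$, so $r>0.97$ there. Cut the surface at the points nearest to the minimum where $r=0.97$. The result is a fold on which $w$ varies by $O(\kappa)$ and $a\ge0.91$. The claim follows.

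We obtain folds $\Sigma_n$ with $T(\Sigma_{n+1})\subset\Sigma_n$, lying in the slabs for $n\ge2$. At the minimum of $r$ on the curve $\eta=0$ of $\Sigma_n$, $n\geq1$, this curve is tangent to a circle $|w|={\rm const}$. Since $|b|\le0.45$, its tangent vector belongs to the unstable cone.

Map this point and vector to $\Sigma_1$ by $T^{n-1}$, normalise the vector, and pass to a limit along a subsequence. The limit point has its whole backward orbit in the slabs. The limit vector lies in all iterated images of the unstable cones, so it is tangent to $W^u(\Gamma_+)$. It is also tangent to $\Sigma_1\subset W^s(P_+)$. This proves (A4) and the theorem. $\Box$\medskip

Several ideas in this proof have earlier sources. Pseudohyperbolicity is due to \cite{TS}. Lemma~\ref{cover} says that $\Gamma_\vs$ is a blender, in the spirit of \cite{BD96}, and Step 8 adapts the folding manifolds of \cite{BD12}. The plan of proving transitivity through dense invariant manifolds of a saddle, using a blender and area expansion, is that of \cite{BKR}.

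The difference lies in the return map. In \cite{BKR} it is singular at a point of the quotient plane and is built from angle doubling, and the equilibrium has two unstable directions. Here it is singular along a line, and the expansion comes from the fast rotation near the saddle-focus. Also, we never factorise over the strong-stable foliation, which is why $C^1$ smoothness is enough.

\section{Wild attractor in system (\ref{sys}) at small $\beta$}\label{model}

\subsection{Homoclinic butterfly}

At $\lambda=\nu=0$, the planar system $\ddot X+\lambda\dot X-\nu X^2\dot X=X-X^3$ is Hamiltonian and has the loops $\pm x_0(t)$, where $x_0=\sqrt2/\cosh t$. The Melnikov integral is
$$-\lambda\int\dot x_0^2\,dt+\nu\int x_0^2\dot x_0^2\,dt=-\frac43\lambda+\frac{16}{15}\nu .$$
So the pair of loops persists on a curve $\nu=\nu_0(\lambda)=\frac54\lambda+O(\lambda^2)$. The eigenvalues of the saddle are $\gamma$ and $-\sigma\gamma$, where $\gamma=(\sqrt{\lambda^2+4}-\lambda)/2$ and $\sigma=\gamma^{-2}$. For $\lambda>0$ we have $\sigma>1$, and $\sigma$ is irrational for all but countably many $\lambda$.

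Put $p=(X,Y)$, $Z+iW=\beta\xi$ and $\nu=\nu_0+\beta\mu$. Then (\ref{sys}) becomes a special case of
\begin{equation}\label{gen}
\begin{array}{l}
\dot p=v(p)+\beta\bigl(\mu v_1(p)+\re(f(p)\xi)\bigr)+O(\beta^{4/3}),\\[3pt]
\dot\xi=(-s+h(p))\xi+g(p)+O(\beta^{4/3}),\qquad s=\alpha+i\omega,
\end{array}
\end{equation}
with $v_1=(0,X^2Y)$, $f=(0,-X)$, $h=0$, $g=X^2$, and no remainders.

We treat the general system (\ref{gen}), as it is needed in \S~\ref{local}. All functions are smooth, $v,v_1,f$ are odd, $h,g$ are even, and $h(0)=g(0)=0$. The remainders are measured in $C^1$ on bounded sets. The planar field $v$ has a saddle at zero with eigenvalues $\gamma$ and $-\sigma\gamma$, where $\sigma>1$ is irrational, and a pair of homoclinic loops $\pm p_0(t)$.

First we check the saddle-focus condition. By Sternberg's theorem \cite{St}, there are smooth local coordinates in which $v$ is the linear field ${\cal L}=\gamma(x\partial_x-\sigma y\partial_y)$, with flow $\Phi_t$. After symmetrisation and scaling, these coordinates are odd and are defined on the unit square. We may assume that $p_0$ leaves the square at $(1,0)$ at a time $t_-$, and first returns at $(0,1)$ at a time $t_+$.

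We use the following standard fact. The equation $({\cal L}+\zeta)G=\phi$, $\zeta\in\mathbb C$, has a local solution of any prescribed finite smoothness, provided $\phi$ is smooth enough and has no Taylor monomials $x^jy^l$ with $\gamma(j-\sigma l)+\zeta=0$. Indeed, a Taylor polynomial is treated termwise. The remainder has the form $x^n\phi_1+y^n\phi_2$ with $n$ large, where $\phi_{1,2}$ can be taken compactly supported. For it the solution is
$$\int_0^\infty e^{-\zeta t}(x^n\phi_1)\circ\Phi_{-t}\,dt-\int_0^\infty e^{\zeta t}(y^n\phi_2)\circ\Phi_t\,dt .$$
In our applications, either $\zeta$ is a fixed real number or $|\im\zeta|\ge|\omega|$. So the bounds are uniform for small $\alpha$.

Solve ${\cal L}G_1=h$ and $({\cal L}+s)G_2=e^{-G_1}g$, with $G_{1,2}$ even and vanishing at zero. At $\beta=0$, the variable $\tilde\xi=e^{-G_1}\xi-G_2$ satisfies $\dot{\tilde\xi}=-s\tilde\xi$.

In the variables $(x,y,\tilde\xi)$, the terms of order $\beta$ vanish at $p=0$. They are polynomials in $\tilde\xi$ and its conjugate, of degree at most one in the equations for $x,y$, and at most two in the equation for $\tilde\xi$. Since $\sigma$ is irrational and $\omega\ne0$, the only resonant terms are $x\partial_x$ and $y\partial_y$. A symmetric change of variables ${\rm id}+\beta G$ removes all the others.

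The system is now locally linear up to $O(\beta^{4/3})$. We divide it by the unstable eigenvalue $\gamma+O(\beta)$ and take $1<q<\min(\sigma,4/3)$. The saddle-focus condition then holds whenever $\alpha\ln(1/\beta)$ has a finite positive limit.

\subsection{The separatrix value}

Let $\Psi(t)$ be a nonzero solution of $\dot\Psi=-Dv(p_0)^\top\Psi$ that decays exponentially at both ends. It is orthogonal to $\dot p_0$. With $h,g,f,v_1$ evaluated at $p_0(t)$, define
$$E(t)=\exp\Bigl(-st+\int_{-\infty}^th\Bigr),\qquad N=\exp\int h\,dt,\qquad I=\int\Psi\cdot v_1\,dt,$$
$$A_1=\int E^{-1}g\,dt,\qquad A_2=\int E\,\Psi\cdot f\,dt,\qquad A=A_1A_2 .$$
These quantities are continuous in $\alpha$ at $\alpha=0$. We call $A$ the {\em complex separatrix value}. It is defined up to a real factor.

\begin{lem}\label{ver}
Suppose that $I\ne0$, $|N|>\kappa$ and $|\re A|<\frac{\varepsilon}{4}|\im A|$ at $\alpha=0$. Put
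$$\alpha=\gamma\ln(|N|/\kappa)/\ln(1/\beta).$$
Then, for a suitable constant $\mu$, system (\ref{gen}) satisfies both conditions of \S~\ref{crit} after a change of coordinates and a scaling of time and of $\beta$. The limit frequency is $\pm\omega/\gamma$.
\end{lem}

{\bf Proof.} It remains to compute the map along the loop $p_0$; the other loop gives the same result by symmetry. At $\beta=0$, the solutions lying over $p_0$ are
$$\xi(t)=E(t)\Bigl(\xi_-+\int_{-\infty}^tE^{-1}g\Bigr),\qquad\xi_-\in\mathbb C .$$
Near the saddle $e^{st}\tilde\xi$ is constant. Letting $t\to\pm\infty$, we find
$$\tilde\xi(t_-)=e^{-st_-}\xi_-,\qquad\tilde\xi(t_+)=e^{-st_+}N(\xi_-+A_1).$$
Write $\xi_-=\kappa A_1w$ and divide $\tilde\xi$ by $e^{-st_+}NA_1$. The departure value becomes $\rho w$, with $\rho=\kappa e^{s(t_+-t_-)}/N$, and the arrival value becomes $1+\kappa w$. Our choice of $\alpha$ gives $|\rho|\beta^{-\alpha/\gamma}\to1$, as required.

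To find the arrival value of $x$, extend $G$ by a cut-off in $p$. To first order in $\beta$, this value is $\beta C_0$ times the integral over $[t_-,t_+]$ of the product of $\Psi$ with the transformed perturbation of the $p$-equation. Here $C_0\ne0$ is a real constant.

The integral can be extended to the whole line, because near the saddle the transformed perturbation is tangent to the axes. The change of variables alters the integrand by the time derivative of $\Psi\cdot G_p$, where $G_p$ is the $p$-component of $G$, and $\Psi\cdot G_p$ vanishes at $\pm\infty$. So we may use the original perturbation in (\ref{gen}). The departure value $y=\beta^q\eta$ contributes only $O(\beta^q)$. Hence, in the $C^1$ sense,
$$x=\beta C_0\bigl(\mu I+I_0+\kappa\re(Aw)+o(1)\bigr),$$
where the real constant $I_0$ comes from the part of $\xi(t)$ that is independent of $\xi_-$.

The coefficient of $\beta b$ is $C_1=-C_0\kappa\im A$. We can make it positive by passing to $\bar\xi$ if necessary, which changes the sign of $\omega$. Choose $\mu$ so that $C_0(\mu I+I_0)=3C_1/5$, and take $C_1\beta$ as the new small parameter. We obtain (\ref{glob}) with $\chi_1=\pm(\re A/\im A)\,a+o(1)$ and $\chi_2=o(1)$. The flight time is smooth and bounded in $C^1$. $\Box$\medskip

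For system (\ref{sys}) we have $N=1$. In the limit $\lambda=\alpha=0$ we can take $\Psi=(-\ddot x_0,\dot x_0)$, and all the integrals are explicit:
$$I=\frac{16}{15},\qquad A_1=\int x_0^2e^{i\omega t}dt=\frac{2\pi\omega}{\sinh(\pi\omega/2)},\qquad A_2=-\int x_0\dot x_0e^{-i\omega t}dt=-\frac{i\omega}{2}A_1 .$$
Therefore
$$A=-\frac{2\pi^2\omega^3}{\sinh^2(\pi\omega/2)}\,i ,$$
which is purely imaginary and nonzero.

Fix $\kappa$ and $\omega\ge\omega_0$ as in Theorem~\ref{criterion}, and take $\varepsilon$ corresponding to $\omega_1=2\omega$. The loop and $\Psi$ depend continuously on $\lambda$, with uniform exponential decay. So the assumptions of Lemma~\ref{ver} hold for all small $\lambda>0$ with irrational $\sigma$. Theorem~\ref{criterion} applies with
$$\alpha=\gamma\ln(1/\kappa)/\ln(1/\beta),\qquad\nu=\nu_0(\lambda)+\mu\beta,$$
and Theorem~\ref{main} follows. $\Box$

\section{Wild attractors at a local bifurcation}\label{local}

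Consider $C^\infty$ families of systems in $\mathbb R^2\times\mathbb C$ which depend on three parameters $e=(e_1,e_2,e_3)$ and are symmetric under $(X,Y,\zeta)\mapsto(-X,-Y,\zeta)$. Assume that at $e=0$ the origin is an equilibrium with linear part
$$\dot X=Y,\qquad\dot Y=0,\qquad\dot\zeta=-i\omega_*\zeta,\qquad\omega_*\ne0 .$$
This is the symmetric Takens--Bogdanov--Hopf bifurcation. We assume that the unfolding is transverse. The parameters can then be chosen so that the complex eigenvalues have real part $-e_3$, and the normal form on the plane $\zeta=0$ is
\begin{equation}\label{tb}
\dot X=Y,\qquad\dot Y=e_1X+e_2Y+c_1X^3+c_2X^2Y+\dots
\end{equation}

\begin{thm}\label{loc}
Among such families with $c_1<0<c_2$, there is a $C^\infty$-residual set with the following property. The point $e=0$ is in the closure of an open set of parameter values at which the system has a robustly transitive wild spiral attractor. These attractors shrink to the equilibrium as $e\to0$.
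\end{thm}

{\bf Proof.} Let ${\cal O}_n$ be the set of families for which, at some $|e|<1/n$, the system and all $C^1$-close systems have such an attractor in the $1/n$-neighbourhood of the origin. This set is open, so it suffices to show that it is dense. As in \cite{BV}, we first make the family rotationally symmetric near the origin and then break this symmetry.

Bring the family to normal form up to a high order, and cut off the remainder in a small neighbourhood of the origin in the phase and parameter spaces. This is a small perturbation in any prescribed $C^r$ norm. Near the origin the family becomes
$$\dot p=v_e(p)+O(|\zeta|^2),\qquad\dot\zeta=\bigl(-e_3-i\omega_e+h_e(p)+O(|\zeta|^2)\bigr)\zeta,$$
where $v_e$ is given by (\ref{tb}) and $h_e=O(|p|^2)$ is even.

For $e_1>0$, scale $X$ by $\sqrt{e_1/|c_1|}$ and time by $1/\sqrt{e_1}$. Up to terms $O(e_1)$, system (\ref{tb}) turns into the planar system of \S~\ref{model}, with $\lambda=-e_2/\sqrt{e_1}$ and $\nu=c_2\sqrt{e_1}/|c_1|$. So the plane $e_3=0$ contains a curve of homoclinic butterflies, issuing from $e=0$, on which $\lambda>0$.

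As $e_1\to0$ along this curve, $\sigma$ tends to $1$ from above and $|\omega_e|/\gamma\to\infty$. Moreover $N\to1$, because $\int|p_0|^2dt=O(\sqrt{e_1})$. Choose a point $e^*$ of the curve, close to zero, at which $\sigma$ is irrational.

Take odd functions $v_1,f$ and an even function $g$, supported near a symmetric pair of points of the loops, such that $I,A_1,A_2\ne0$. Multiplying $g$ by a complex constant, we make $A$ purely imaginary. Now add
$$\beta\mu v_1+\beta^{1/3}\re(f\zeta)\quad\mbox{to }\dot p,\qquad-\alpha\zeta+\beta^{2/3}g\quad\mbox{to }\dot\zeta,$$
with $\alpha$ and $\mu$ from Lemma~\ref{ver}. Multiply these terms by a fixed cut-off function which equals $1$ near the loops at $e=e^*$ and vanishes near $e=0$.

The perturbation tends to zero in $C^\infty$ as $\beta\to0$. At $e=e^*$, the substitution $\zeta=\beta^{2/3}\xi$ brings the system to the form (\ref{gen}). By Lemma~\ref{ver} and Theorem~\ref{criterion}, the perturbed family lies in ${\cal O}_n$. $\Box$\medskip

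We conclude with a limitation of the method. The Lorenz system studied in \cite{GKT} reduces to (\ref{sys}) with $\nu=0$ and an additional term $-\omega X^2$ in the last equation. Its oscillator is therefore not weakly coupled when $\omega$ is large, and our criterion does not apply. A proof for that particular system is still missing. We also do not know whether the attractors found here carry a physical measure.

\end{document}
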